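\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bg}{\mathbf{g}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\wt}{wt}

\title{The Minimum Distance of Linear Codes with an Excluded Minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q$ be a power of a prime $p$, and consider a class of $q$-ary linear codes that is closed under puncturing and shortening and omits some code defined over $\F_p$. Geelen, Gerards and Whittle conjectured that the minimum distance can be computed in polynomial time in every such class. Our first aim is to show that the light codewords of these codes have large parts of their supports in common. Our second aim is to use this to prove the conjecture. The algorithm is deterministic and uses no matroid structure theorem. Our third aim is to apply it to the girth of matroids and to list decoding up to any fixed multiple of the minimum distance.
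\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a power of a prime $p$. A \emph{code} of length $n$ is a subspace $\C$ of $\F_q^n$. We write $\supp\bv$ for the set of nonzero coordinates of a vector $\bv$, $\wt(\bv)$ for the size of this set, and $d(\C)$ for the least weight of a nonzero codeword. To \emph{puncture} $\C$ is to delete a coordinate. To \emph{shorten} $\C$ is to keep the codewords that vanish at a coordinate and then delete it. A \emph{minor} of $\C$ is a code obtained by these operations, up to permuting and scaling coordinates.

Throughout, $\N$ is a fixed $q$-ary code that has a generator matrix with entries in $\F_p$. A code is \emph{$\N$-free} if $\N$ is not one of its minors. When $q$ is prime, every proper minor-closed class of codes consists of $\N$-free codes for some $\N$.

Vardy \cite{V} proved that computing $d(\C)$ is NP-hard for binary codes. For the cycle code and the cut code of a graph, however, the problem asks for a shortest cycle and a minimum cut, and both can be found in polynomial time. In 2013, Geelen, Gerards and Whittle proposed that excluding a minor is all that matters. They stated this for the girth of matroids \cite[Conjectures 5.1 and 5.2]{GGW}. For codes it reads as follows.

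\begin{conj}[Geelen--Gerards--Whittle]\label{conj}
There is a polynomial-time algorithm that computes $d(\C)$ from a generator matrix of an $\N$-free code $\C$.
\end{conj}

For regular codes and some related families this follows from decomposition theorems such as Seymour's \cite{Se}; see Kashyap \cite{Ka}. A further case was obtained using randomization.

\begin{lem}[Geelen--Kapadia \cite{GK}]
For fixed $t$, the girth and the cogirth of a binary matroid given as a rank-$t$ perturbation of a graphic matroid can be computed in randomized polynomial time.
\end{lem}

Gurjar and Vishnoi \cite{GV} showed that a regular code has polynomially many codewords of weight within a constant factor of the minimum. Very recently, their bounds were sharpened by Streit \cite{St} and by Chandrasekaran, Chekuri and Zhu \cite{CCZ}. The latter authors find short circuits of regular matroids by random deletion. They ask whether this works in every proper minor-closed class of binary matroids, which would give a randomized form of the binary conjecture.

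Our approach is related to the criterion of Lu, Wu and Cao for a codeword to be \emph{minimal}, that is, for its support to contain the supports of its scalar multiples only. Let $D=\{\bg_1,\dots,\bg_n\}\subseteq\F_q^k$ be the multiset of columns of a generator matrix, and put $\bc(\by)=(\by\bg_1^T,\dots,\by\bg_n^T)$.

\begin{lem}[Lu--Wu--Cao \cite{LWC}]\label{LWC}
For $\by\ne\mathbf 0$, the codeword $\bc(\by)$ is minimal if and only if $D\cap\by^\perp$ spans the hyperplane $\by^\perp$.
\end{lem}

A codeword of minimum weight is minimal, so it can be recovered from a set of its zero coordinates that spans its hyperplane. The proof of Lemma \ref{LWC} shows that such a set spans precisely when it meets the support of every codeword other than the multiples of the given one. In the same spirit, we seek a set that avoids one unknown support and meets the others. There are too many other supports to handle one at a time, so our first aim is to show that they can be met in large groups. Logarithms are to base $2$.

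\begin{thm}\label{piece}
There are $\varepsilon>0$ and a positive integer $K$, depending only on $q$ and $\N$, with the following property. Let $\C$ be an $\N$-free code of length at most $n$, where $n\ge2$. Let $1\le d\le d(\C)$ and $\alpha\ge2$ be real, and let $\mu$ be a probability measure on the nonzero codewords of weight at most $\alpha d$. Then some set $P$ of at least $\varepsilon d$ coordinates satisfies
\[
\mu\{\bc: P\subseteq\supp\bc\}\ \ge\ n^{-K}\,2^{-(\alpha\log 2d)^K}.
\]
\end{thm}

The point is that neither $\varepsilon$ nor the exponent of $n$ depends on $\alpha$. The sets $P$ take over the role that short paths play for cycles of graphs in \cite{Su,CCZ}. Our second aim is to prove Conjecture \ref{conj}, in a stronger form.

\begin{thm}\label{main}
Fix $q$, $\N$ and a positive integer $\beta$. There is a deterministic polynomial-time algorithm that, given a generator matrix of a nonzero $\N$-free code $\C$, computes $d(\C)$ and lists all codewords of weight at most $\beta d(\C)$.
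\end{thm}

Our third aim is to deduce the matroid form of the conjecture and a list decoding algorithm.

Section \ref{s2} collects the tools we need. Theorem \ref{piece} is proved in Section \ref{s3} and Theorem \ref{main} in Section \ref{s4}. Section \ref{s5} contains the applications, and Section \ref{s6} some closing comments.

\section{Preliminaries}\label{s2}

Constants in this section and the next depend only on $q$ and $\N$.

\subsection{Spans and information sets}
For a set $S$ of coordinates, let $\C_S$ be the subcode of codewords supported in $S$. Regarded as a code on $S$, it is a minor of $\C$. The observation behind Lemma \ref{LWC} is that $\bc(\by)\in\C_S$ exactly when $\by$ is orthogonal to all columns outside $S$. Hence
\begin{equation}\label{span}
\dim\C_S=k-\dim\operatorname{Span}\{\bg_i:i\notin S\}.
\end{equation}
In terms of columns, shortening at a coordinate is passing to the quotient by its column. Duality exchanges puncturing and shortening. Thus the dual of an $\N$-free code is $\N^\perp$-free, and $\N^\perp$ also has a generator matrix over $\F_p$.

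An \emph{information set} is a set of coordinates whose columns form a basis of $\F_q^k$. By \eqref{span}, the base packing theorem takes the following form.

\begin{lem}[Edmonds \cite{E}]\label{edmonds}
A nonzero code $\C$ has $m$ disjoint information sets if and only if $|S|\ge m\dim\C_S$ for every $S$. A largest family of disjoint information sets can be found in polynomial time.
\end{lem}

\subsection{Cubes}
A set $\mathcal F\subseteq\F_q^m$ \emph{has a $u$-cube} if its projection to some $u$ coordinates contains a product of $u$ two-element sets. We use the following version of Sauer's lemma, due to Haussler and Long \cite{HL}, together with an observation of Assouad \cite{As}.

\begin{lem}\label{cube}
Let $\mathcal F\subseteq\F_q^m$, where $m\ge1$.
\begin{enumerate}
\item If $\mathcal F$ has no $u$-cube, then $|\mathcal F|\le(q^2m)^u$.
\item If $\mathcal F$ has a $2^j$-cube, where $j\geq 2$, then some $j$ distinct members of $\mathcal F$ are the rows of a matrix with at least $2^{j-1}$ distinct columns.
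\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\mathcal F'$ be the projection to the first $m-1$ coordinates. For each pair $\{x,y\}\subseteq\F_q$, let $\mathcal F_{xy}\subseteq\mathcal F'$ consist of the vectors that extend by both $x$ and $y$. Then $|\mathcal F|\le|\mathcal F'|+\sum|\mathcal F_{xy}|$, and no $\mathcal F_{xy}$ has a $(u-1)$-cube. Induction gives $|\mathcal F|\le\sum_{i<u}\binom mi\binom q2^i\le(q^2m)^u$.

(2) Order $\F_q$, and label the coordinates of the cube by $\{0,1\}^j$. Let row $i$ take the smaller or the larger of the two values at a coordinate according to bit $i$ of its label. Each of the $2^j-2$ nonconstant labels can be read off from its column.
\end{proof}

\subsection{Consequences of excluding a minor}
We begin with a weak form of the growth rate theorem \cite{GKW}, which has a short direct proof.

\begin{lem}\label{growth}
There is a constant $u$ such that a generator matrix of an $\N$-free code of dimension $r\ge1$ has at most $(q^2r)^u$ distinct columns.
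\end{lem}

\begin{proof}
Let $(a_{ji})$ be an $h\times m$ generator matrix of $\N$ with entries in $\{0,\dots,p-1\}$, and put $u=hp+m+2$. Let $\mathcal B$ be the code whose columns are the nonzero $0/1$ vectors of length $u-1$.

We first check that $\N$ is a minor of $\mathcal B$. Name the unit vectors $e_j$, $f_{jl}$ and $z_i$, where $1\le j\le h$, $1\le l<p$ and $0\le i\le m$. Shorten at all the columns $e_j+f_{jl}$ and $z_i$. The $e_j$ form a basis of the quotient, and the $m$ columns
\[
z_0+z_i+\sum_j\sum_{l\le a_{ji}}f_{jl}\qquad(1\le i\le m)
\]
become the negatives of the columns of $\N$.

Now suppose a code violates the bound, and choose a generator matrix containing an identity matrix. By Lemma \ref{cube}, its set of columns has a $u$-cube. Shorten at the unit columns belonging to the other $r-u$ rows, and rescale the rows. The columns now include all nonzero vectors of $\mathbf a+\{0,1\}^u$ for some $\mathbf a$. If $\mathbf a=\mathbf 0$, we obtain $\mathcal B$ by puncturing. Otherwise choose $j$ with $a_j\neq0$ and shorten at $\mathbf a$. The columns $\mathbf a+\bx$ with $\bx\in\{0,1\}^u$, $\bx\ne\mathbf0$ and $x_j=0$ then give $\mathcal B$. In both cases $\N$ is a minor.
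\end{proof}

The next lemma follows Davies, Hatzel, Knauer, McCarty and Ueckerdt \cite{DHKMU}, who combine growth rates with a packing bound to find two close fundamental circuits. For our purposes Dudley's sampling argument \cite{Du} suffices.

\begin{lem}\label{light}
There is a constant $b\geq1$ with the following properties. Let $\C$ be $\N$-free, and let $\omega$ assign positive weights to a set $S$ of coordinates.
\begin{enumerate}
\item If $r=\dim\C_S\ge1$, then some nonzero $\bx\in\C_S$ has $\omega(\supp\bx)\le b\,r^{-1/b}\omega(S)$.
\item If some members of $\C_S$ are the rows of a matrix with at least $m\ge2$ distinct columns, then some nonzero $\bx\in\C_S$ has $\omega(\supp\bx)\le b\,m^{-1/b}\omega(S)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $u$ so that Lemma \ref{growth} holds for both $\N$ and $\N^\perp$. Let $\delta\omega(S)$ be the least $\omega$-weight of a nonzero member of $\C_S$. Take a generator matrix of $\C_S$ that is the identity on an information set $I$.

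Sample $s=\lceil2\ln(2r)/\delta\rceil$ coordinates independently, with probabilities proportional to $\omega$. Two given rows agree on the sample with probability at most $(1-\delta)^s\le(2r)^{-2}$. So there is a set $T\subseteq S$ with $|T|\le s$ on which all rows are distinct. At least $r-s$ rows vanish on $T\cap I$, and these are distinct on $T\setminus I$.

The code $\C_S$ punctured to $I\cup T$ has a generator matrix $(\mathrm{Id}\mid A)$. Its dual is $\N^\perp$-free, has dimension at most $s$, and is generated by $(-A^T\mid\mathrm{Id})$. By Lemma \ref{growth}, $A$ has at most $(q^2s)^u$ distinct rows. Hence $r\le s+(q^2s)^u\le(2q^2s)^u$. Since $s\le4\ln(2r)/\delta$, we get $\delta\le8q^2r^{-1/u}\ln(2r)$, which proves (1).

In (2), a generator matrix of $\C_S$ has at least $m-1$ distinct nonzero columns. Thus $(q^2r)^u\ge m/2$, and (2) follows from (1) after enlarging $b$.
\end{proof}

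\begin{lem}\label{trace}
There is a constant $a\ge1$ with the following property. If $\C$ is $\N$-free, $0<d\le d(\C)$ and $\alpha\ge2$, then for $s\geq 1$ the codewords of weight at most $\alpha d$ have at most $(2s)^{\alpha^a}$ distinct restrictions to any set of at most $s$ coordinates.
\end{lem}

\begin{proof}
Suppose these codewords have a $2^j$-cube with $j\ge2$. Take the $j$ codewords given by Lemma \ref{cube}(2), and apply Lemma \ref{light}(2) with unit weights to the union of their supports. This gives $d\le b\,2^{-(j-1)/b}j\alpha d$, so $2^j=O(\alpha^{2b})$. Now apply Lemma \ref{cube}(1) to the restrictions.
\end{proof}

The last lemma implies that $\N$-free codes are not asymptotically good. Nelson and van Zwam \cite{NZ} derived that fact from the structure theorem announced in \cite{GGW}.

\begin{lem}\label{moore}
There is a constant $K_0$ such that, if $\C$ is a nonzero $\N$-free code of length at most $n$, where $n\ge2$, then $\dim\C_S\le K_0|S|\log n/d(\C)$ for every $S$.
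\end{lem}

\begin{proof}
Put $d=d(\C)$. We shorten $\C_S$ in rounds $j=0,1,\dots$ until the zero code remains, keeping all nonzero weights at least $2^jd$ at the start of round $j$. In particular, round $j$ occurs only if $2^jd\le|S|$. By Lemma \ref{trace}, the current code has at most $(2n)^{2^a}$ nonzero codewords of weight at most $2^{j+1}d$. A random coordinate of $S$ lies in the support of each with probability at least $2^jd/|S|$. Hence some set of at most
\[
\bigl(1+2^a\ln(2n)\bigr)\frac{|S|}{2^jd}
\]
coordinates meets all these supports, and we shorten there. Each shortening lowers the dimension by at most one. Summing over $j$ gives the bound.
\end{proof}

\section{A common part of many light codewords}\label{s3}

Let $\C,n,d,\alpha,\mu$ be as in Theorem \ref{piece}. In this section a \emph{word} is a nonzero codeword of weight at most $\alpha d$. We must bound from below
\[
\eta=\max_{|P|\ge\varepsilon d}\mu\{\bc:P\subseteq\supp\bc\}.
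\]
Fix an integer $J\ge2$ with $3Jb\,2^{-(J-1)/b}\le1/20$, and put $\varepsilon=1/(20J)$. Define
\begin{gather*}
\Lambda=(4J\alpha d)^{\alpha^a},\qquad s=\lceil\log\Lambda\rceil+1,\qquad \theta=\tfrac18(2\alpha d)^{-s},\\
\Gamma=8J\Lambda^2/\theta,\qquad R=(q^2n)^{2^J}+1.
\end{gather*}
Of these numbers only $R$ depends on $n$, and $R$ does not depend on $\alpha$ or $d$.

Let $B$ be a set of at most $2J\alpha d$ coordinates. By Lemma \ref{trace}, the words have at most $\Lambda$ restrictions to $B$. Therefore
\begin{equation}\label{overlap}
\mu\{\bc:|B\cap\supp\bc|\ge\varepsilon d\}\le\Lambda\eta.
\end{equation}

We need some terminology. For $0<L\le\alpha d$, an \emph{$L$-segment} of a word $\bc$ is a vector $\bv$, not necessarily in $\C$, such that
\[
\wt(\bv)\le L,\qquad|\supp\bv\cap\supp\bc|\ge\varepsilon d,\qquad|\supp\bv\setminus\supp\bc|\le d/10.
\]
An \emph{$L$-class} is a set of words, each with a chosen $L$-segment, such that all the chosen segments lie in one coset of $\C$. For cycles in a graph, one may think of subpaths with the same two ends. An \emph{$(L,\gamma)$-system} is a family of disjoint $L$-classes, each of measure at least $\gamma>0$, whose total measure is at least $R^J\gamma$.

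We shall halve $L$ repeatedly, each time losing a factor in $\gamma$ that is independent of $n$.

\begin{prop}\label{one}
Let $\mathcal A$ be the union of the classes of an $(L,\gamma)$-system, and suppose that $\eta\le\gamma/\Gamma^2$. Then some subset of $\mathcal A$ of measure at least $\gamma/\Gamma$ can be made into an $(L/2)$-class.
\end{prop}

\begin{proof}
The chosen segments of words $\bc,\bc',\bc_i,\bc_i'$ will be denoted by $\bv,\bv',\bv_i,\bv_i'$.

\smallskip
\emph{Step 1: a set of coordinates that sees one segment of a pair and misses the other.}
Choose $\bc$ from $\mu$ conditioned on $\mathcal A$, and then $\bc'$ from $\mu$ conditioned on the class of $\bc$. The pair is exchangeable, so $\wt(\bv)\ge\wt(\bv')$ with probability at least $1/2$. By \eqref{overlap}, the probability that $|\supp\bv\cap\supp\bc'|\ge\varepsilon d$ is at most $\Lambda\eta/\gamma\le1/4$. So with probability at least $1/4$,
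\[
\wt(\bv)\ge\wt(\bv')\quad\text{and}\quad|\supp\bv\cap\supp\bc'|<\varepsilon d.
\]
In this event $\bv\ne\bv'$. Thus $\bv-\bv'$ is a nonzero codeword, and $\wt(\bv)\ge d/2$. The set $F=(\supp\bv\cap\supp\bc)\setminus\supp\bv'$ then satisfies
\[
|F|\ge d/2-d/10-(\varepsilon d+d/10)\ge d/4.
\]

Call a set $T_0$ \emph{rare} if $|T_0|\le s$ and the words whose supports contain $T_0$ have measure at most $\Lambda\eta$. We claim that $F$ has a rare subset. Sample $s$ points of $F$ independently and uniformly. Words cut out at most $\Lambda$ subsets of $F$, and each one of size less than $|F|/2$ contains the sample with probability at most $2^{-s}\le1/(2\Lambda)$. So for some sample, every word whose support contains it has at least $d/8\ge\varepsilon d$ nonzero coordinates in $F$. This sample is rare by \eqref{overlap}.

For a set $T$ of coordinates, call $(\bc,\bc')$ \emph{good} if $\bv'$ vanishes on $T$ and $T\cap\supp\bv\cap\supp\bc$ has a rare subset. Put each coordinate into $T$ independently with probability $1/(2\alpha d)$. In the event above, $T$ contains a given rare subset of $F$ with probability at least $(2\alpha d)^{-s}$. Independently, it misses $\supp\bv'$ with probability at least $1/2$. Hence we can fix $T$ so that the pair is good with probability at least $\theta$.

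Call $\bc$ \emph{useful} if the pair is good with conditional probability at least $\theta/2$ given $\bc$. Then:
\begin{itemize}
\item[(a)] the useful words have measure at least $R^J\gamma\theta/2$;
\item[(b)] in the class of a useful word, the words whose segments vanish on $T$ have measure at least $\gamma\theta/2$;
\item[(c)] the useful words with a prescribed restriction $\bv|_T$ have measure at most $(2\alpha d)^s\Lambda\eta$.
\end{itemize}
To see (c), note that the support of each such word contains a rare subset of $\supp(\bv|_T)$, and there are at most $(2\alpha d)^s$ such subsets.

\smallskip
\emph{Step 2: a much lighter codeword.}
Let $\nu$ be $\mu$ conditioned on the useful words. Call a tuple $(\bc_1,\dots,\bc_J)$ of useful words \emph{rich} if the matrix with rows $\bv_i|_T$ has at least $2^{J-1}$ distinct columns.

Take $R$ independent samples from $\nu$. By (a) and (c), the probability that two of their segments agree on $T$ is at most
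\[
\frac{R^2}{2}\cdot\frac{(2\alpha d)^s\Lambda\eta}{R^J\gamma\theta/2}\le\frac{\Lambda}{8\theta^2\Gamma^2}\le\frac12.
\]
If no two agree, then Lemma \ref{cube} and the choice of $R$ show that some $J$ of the samples form a rich tuple. By the union bound, $J$ independent samples from $\nu$ are rich with probability at least $1/(2R^J)$.

Now choose $J$ independent pairs $(\bc_i,\bc_i')$ as follows. Draw $\bc_i$ from $\nu$. Then draw $\bc_i'$ from $\mu$ conditioned on the words of the same class whose segments vanish on $T$. Put
\[
S=\bigcup_i(\supp\bv_i\cup\supp\bv_i'),\qquad
E=\bigcup_i\bigl((\supp\bv_i\setminus\supp\bc_i)\cup(\supp\bv_i'\setminus\supp\bc_i')\bigr).
\]
Give the points of $S\setminus E$ weight $1/L$, and those of $E$ weight $1/L+1/d$. The total weight is at most $2J+J/5\le3J$.

Suppose $(\bc_1,\dots,\bc_J)$ is rich. The vectors $\bv_i-\bv_i'$ lie in $\C_S$ and agree with the $\bv_i$ on $T$. By Lemma \ref{light}(2) and the choice of $J$, there is a nonzero $\bx\in\C_S$ with
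\begin{equation}\label{x}
\wt(\bx)\le L/20,\qquad|\supp\bx\cap E|\le d/20.
\end{equation}
In particular $\bx$ is a word. Fix one such $\bx$ for every outcome with a rich tuple. Among these outcomes, define the events
\begin{align*}
\mathcal E_i'&:\quad|\supp\bx\cap\supp\bc_i'|\ge\varepsilon d,\\
\mathcal E_i&:\quad|\supp\bx\cap\supp\bc_i|\ge\varepsilon d\ \text{ and }\ |\supp\bx\cap\supp\bc_i'|<\varepsilon d.
\end{align*}
At least $19d/20$ points of $\supp\bx$ lie outside $E$, and they are covered by the supports of the $2J$ words. So at least one of these events occurs whenever the tuple is rich.

\smallskip
\emph{Step 3: the new class.}
We claim that there are a set $B$ with $|B|\le2J\alpha d$ and a set $\mathcal W\subseteq\mathcal A$ with $\mu(\mathcal W)\ge\gamma\theta/(8J)$ such that each $\bc\in\mathcal W$ has an associated word $\bx$ with
\begin{equation}\label{claim}
\wt(\bx)\le L/2,\quad|\supp\bx\cap\supp\bc|\ge\varepsilon d,\quad|\supp\bx\setminus(B\cup\supp\bc)|\le d/10.
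\end{equation}

First suppose that, conditioned on some rich tuple $(\bc_1,\dots,\bc_J)$, the event $\bigcup_i\mathcal E_i'$ has probability at least $1/2$. Fix this tuple. We can also fix $i$ and all $\bc_j'$ with $j\ne i$ so that $\mathcal E_i'$ has probability at least $1/(2J)$ over the choice of $\bc_i'$. Let $\mathcal W$ be the set of successful choices. By (b), $\mu(\mathcal W)\ge\gamma\theta/(4J)$. Let $B$ be the union of the supports of the $2J-1$ fixed segments. Then $\supp\bx\setminus(B\cup\supp\bc_i')\subseteq E$, so \eqref{claim} follows from \eqref{x}.

Otherwise $\bigcup_i\mathcal E_i$ has conditional probability at least $1/2$ for every rich tuple. Then some $\mathcal E_i$ has unconditional probability at least $1/(4JR^J)$. Since the pairs are independent, we can fix the pairs with index $j\ne i$ so that this bound still holds. Let $\mathcal W$ be the set of words $\bc_i$ for which some $\bc_i'$ makes $\mathcal E_i$ occur. Then $\nu(\mathcal W)\ge1/(4JR^J)$, so (a) gives $\mu(\mathcal W)\ge\gamma\theta/(8J)$. Let $B$ be the union of the supports of the $2J-2$ fixed segments. Now
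\[
\supp\bx\setminus(B\cup\supp\bc_i)\subseteq\supp\bx\cap(E\cup\supp\bc_i'),
\]
and the right side has at most $d/20+\varepsilon d\le d/10$ points. This proves the claim.

For $\bc\in\mathcal W$, let $\bz$ be obtained from its word $\bx$ by setting the entries in $B\setminus\supp\bc$ to zero. By \eqref{claim}, $\bz$ is an $(L/2)$-segment of $\bc$. The vector $\bz-\bx$ is determined by $\bx|_B$ and $\bc|_B$, so it takes at most $\Lambda^2$ values. As $\bx\in\C$, these segments lie in at most $\Lambda^2$ cosets. One coset accounts for measure at least $\gamma\theta/(8J\Lambda^2)=\gamma/\Gamma$.
\end{proof}

\begin{prop}\label{many}
If an $(L,\gamma)$-system exists and $\eta\le\gamma/(4\Gamma^2)$, then an $(L/2,\gamma/(4\Gamma))$-system exists.
\end{prop}

\begin{proof}
Let $\mathcal A$ be the union of the given classes. Take a maximal family of disjoint $(L/2)$-classes in $\mathcal A$, each of measure at least $\gamma/(4\Gamma)$, and let $\mathcal U$ be their union. It suffices to show that $\mu(\mathcal U)\ge\mu(\mathcal A)/4$.

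Suppose not. The old classes that have more than half their measure in $\mathcal U$ have total measure less than $\mu(\mathcal A)/2$. Discard them, and remove $\mathcal U$ from the others. Each remaining class has measure at least $\gamma/2$, and their total measure is at least $\mu(\mathcal A)/4$. They form an $(L,\gamma/4)$-system disjoint from $\mathcal U$, so Proposition \ref{one} contradicts maximality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{piece}]
Every word is an $\alpha d$-segment of itself and lies in the coset $\C$. So the set of all words is an $(\alpha d,R^{-J})$-system with one class. Put $h=\lceil\log(\alpha/\varepsilon)\rceil+1$. If $\eta\le R^{-J}(4\Gamma)^{-h-1}$, then Proposition \ref{many} can be applied $h$ times. It produces $L$-segments with $L<\varepsilon d$, which is impossible. Hence
\[
\eta>R^{-J}(4\Gamma)^{-h-1}.
\]
Here $R^J=n^{O(1)}$, $h=O(\log\alpha)$ and $\log(4\Gamma)=O(\alpha^a\log^2(2\alpha d))$. Since $\alpha\log2d\ge2$, the theorem follows for a large enough constant $K$.
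\end{proof}

\section{The minimum distance of codes with an excluded minor}\label{s4}

We prove three propositions and then deduce Theorem \ref{main}. The first supplies candidates for sets of zero coordinates of an unknown codeword. It uses expander walks in the manner of Alon, Feige, Wigderson and Zuckerman \cite{AFWZ}.

\begin{prop}\label{hit}
Fix $0<\kappa\le1$ and $K'>0$. Given integers $n\ge2$ and $1\le w\le n$, one can construct in time $n^{O(1)}$ a multiset $\mathcal Z$ of subsets of $\{1,\dots,n\}$ with the following property. Every set $X$ with $|X|\le w$ is disjoint from some member of $\mathcal Z$. Moreover, if $P\cap X=\emptyset$ and $|P|\ge\kappa w$, then a uniformly random $Z\in\mathcal Z$ satisfies
\[
\Pr(Z\cap P=\emptyset\mid Z\cap X=\emptyset)<n^{-K'}.
\]
\end{prop}

\begin{proof}
Take a prime $Q$ with $8n<Q\le16n$, and put $\rho=\lfloor Q/(4w)\rfloor/Q$, so that $1/(8w)\le\rho\le1/(4w)$. For $(x,y)\in\mathbb Z_Q^2$ let
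\[
Y_{x,y}=\{1\le i\le n:(xi+y\bmod Q)<\rho Q\}.
\]
For random $(x,y)$, the events $i\in Y_{x,y}$ are pairwise independent and have probability $\rho$.

Put $\lambda=\kappa/64$. A fixed power of the Margulis--Gabber--Galil graph \cite[Section 8]{HLW} is an explicit regular multigraph on $\mathbb Z_Q^2$ of constant degree. Its transition matrix $M$ is symmetric, and its nontrivial eigenvalues have absolute value at most $\lambda$. Choose an even $\ell=O(\log n)$ with $(1-\kappa/32)^\ell<n^{-K'}$. For each walk of length $\ell$, put into $\mathcal Z$ the union of the sets $Y_{x,y}$ over its vertices. There are $n^{O(1)}$ walks.

Let $G$ be a nonempty set of vertices of density $g$. Let $M_G$ be the corresponding principal submatrix and $f$ the constant unit vector on $G$. A random walk stays in $G$ with probability $g\langle f,M_G^\ell f\rangle$. We have $\|M_G\|\le g+\lambda$, so this probability is at most $g(g+\lambda)^\ell$. Also $\langle f,M_Gf\rangle\ge g-\lambda$. Since $\ell$ is even, the spectral theorem and Jensen's inequality give the lower bound $g(g-\lambda)^\ell$ when $g\ge\lambda$.

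Let $g$ and $g'$ be the densities of the vertices whose sets miss $X$ and $X\cup P$, respectively. Then $g\ge3/4$, which gives the first assertion. We may assume that $|P|=\lceil\kappa w\rceil\le w$. The probability that $Y_{x,y}\cap(X\cup P)$ is a single point of $P$ is at least $|P|\rho(1-2w\rho)\ge\kappa/16$. Thus $g'\le g-4\lambda$, and the conditional probability is at most
\[
\Bigl(\frac{g-3\lambda}{g-\lambda}\Bigr)^\ell\le(1-\kappa/32)^\ell<n^{-K'}.\qedhere
\]
\end{proof}

In the next two propositions $n$ is only an upper bound on the length. We may therefore assume that $n$ is large in terms of $q$, $\N$ and $\beta$.

We first treat small distances. We raise the distance in rounds, a device familiar from the isolation argument of Fenner, Gurjar and Thierauf \cite{FGT}. Theorem \ref{piece} makes a constant number of rounds sufficient. The last step imitates Karger's use of tree packings \cite{Kar}.

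\begin{prop}\label{small}
Fix a positive integer $\beta$. Given a nonzero $\N$-free code $\C$ of length at most $n$ and a positive integer $d\le\min\{d(\C),\log^3n\}$, one can list all codewords of weight at most $\beta d$ in time $n^{O(1)}$.
\end{prop}

\begin{proof}
Put $w=(\beta+1)d$. By Lemma \ref{light}(1), there is an integer constant $r_0\ge1$ such that $\dim\C_S\le r_0$ whenever $|S|\le w$. Construct $\mathcal Z$ by Proposition \ref{hit}, with $\kappa=\varepsilon/(r_0(\beta+1))$ and $K'=K+1$. Put $t=4K$.

For every $(Z_1,\dots,Z_t)\in\mathcal Z^t$, the algorithm does the following.
\begin{enumerate}
\item Compute the subcode $\C'$ of codewords vanishing on $Z_1\cup\dots\cup Z_t$.
\item If $\C'\ne0$, find a largest family of disjoint information sets of $\C'$.
\item Generate all members of $\C'$ that have at most $2\beta(r_0+1)$ nonzero entries on one of these sets. Output those of weight at most $\beta d$.
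\end{enumerate}
It also outputs $\mathbf0$. As $t$ and $r_0$ are constants, this takes polynomial time. Let $\bc\ne\mathbf0$ be a codeword of weight at most $\beta d$. We show that $\bc$ is found.

First we enlarge its support. Start with $X=\supp\bc$. While some codeword has at least one and at most $d/r_0$ nonzero coordinates outside $X$, add them to $X$. Each step increases $\dim\C_X$. After $r_0$ steps we would have $|X|\le w$ and $\dim\C_X>r_0$, so the process stops earlier. At the end, $|X|\le w$ and $\dim\C_X\le r_0$. In the code $\C^{(0)}$ obtained by puncturing at $X$, every nonzero weight is at least $d_0=\max\{1,d/r_0\}$.

Next put $\alpha=(\log n)^{1/(2K)}$ and $d_j=\alpha^jd_0$. We choose $Z_1,\dots,Z_t\in\mathcal Z$ disjoint from $X$ so that the code $\C^{(j)}$, obtained by shortening $\C^{(0)}$ at $Z_1\cup\dots\cup Z_j$, has no nonzero weight below $d_j$.

Suppose that $Z_1,\dots,Z_j$ have been chosen, $j<t$, and no choice of $Z_{j+1}$ works. Then for every $Z\in\mathcal Z$ disjoint from $X$ there is a nonzero $\bc_Z\in\C^{(j)}$ of weight at most $\alpha d_j$ whose support misses $Z$. Let $\mu$ be the distribution of $\bc_Z$ for a uniformly random such $Z$. Since $d_j\le\log^5n$, we have
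\[
(\alpha\log2d_j)^K=O\bigl(\sqrt{\log n}\,(\log\log n)^K\bigr)\le\log n.
\]
Theorem \ref{piece}, applied to $\C^{(j)}$, gives a set $P$ disjoint from $X$ with $|P|\ge\varepsilon d_j\ge\kappa w$, such that $P\subseteq\supp\bc_Z$ with probability at least $n^{-K-1}$. In that event $Z\cap P=\emptyset$. This contradicts Proposition \ref{hit}, so the required sets exist.

Finally, consider the subcode $\C'$ for this tuple. It contains $\bc$. Puncturing at $X$ maps $\C'$ into $\C^{(t)}$, with a kernel of dimension at most $r_0$. We have $d_t\ge d\log^2n/r_0\ge K_0d\log n$. So Lemma \ref{moore} gives $\dim\C'_S\le r_0+|S|/d$ for every $S$. If $\C'_S\ne0$ then $|S|\ge d$, and therefore in all cases
\[
\dim\C'_S\le(r_0+1)|S|/d.
\]
By Lemma \ref{edmonds}, the number of information sets found in step (2) is at least
\[
\max\{1,\lfloor d/(r_0+1)\rfloor\}\ge\frac{d}{2(r_0+1)}.
\]
One of them contains at most $2\beta(r_0+1)$ points of $\supp\bc$. Hence step (3) outputs $\bc$.
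\end{proof}

We now remove the restriction on $d$ by passing to punctured codes. The construction is a deterministic counterpart of the sampling step in \cite{Kar}.

\begin{prop}\label{large}
Proposition \ref{small} holds for every positive integer $d\le d(\C)$.
\end{prop}

\begin{proof}
Assume that $d>\log^3n$. Let $A\ge K_0$ be an integer constant, large in terms of $a$. Choose $t$ with $\log^2n\le2^t<2\log^2n$. For $0\le j\le t$, let $M_j$ be the largest power of two with
\[
M_j\le\frac{d}{A(2^j+\log n)}.
\]
Since $n$ is large, each $M_j$ is a positive integer dividing $M_0$. We construct sets of coordinates $S_i^{(j)}$, for $0\le i<M_0$ and $0\le j\le t$, such that
\begin{equation}\label{inv}
|\supp\bx\cap S_i^{(j)}|\ge2^j\quad\text{for all nonzero }\bx\in\C.
\end{equation}
In particular, a codeword can be recovered from its restriction to any of these sets.

By Lemmas \ref{moore} and \ref{edmonds}, we can take the $S_i^{(0)}$ to be disjoint information sets. Now let $j\ge1$. For each $i$, apply Proposition \ref{small} to $\C$ punctured to $S_i^{(j-1)}$, with distance bound $2^{j-1}$ and factor $2$. This lists the nonzero codewords having at most $2^j$ nonzero entries on $S_i^{(j-1)}$. Let $\mathcal L$ be the union of these lists. By Lemma \ref{trace}, $|\mathcal L|\le n(2n)^{2^a}$.

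For a partition of all the coordinates into parts $T_0,\dots,T_{M_j-1}$, put
\[
\Phi=\sum_{\bx\in\mathcal L}\ \sum_{m=0}^{M_j-1}2^{\,2^j-|\supp\bx\cap T_m|}.
\]
If the coordinates are assigned to parts independently and uniformly, then
\[
\mathbb E\,\Phi\le n^2(2n)^{2^a}\,2^{2^j}\Bigl(1-\frac1{2M_j}\Bigr)^{d}
\le n^2(2n)^{2^a}\,2^{2^j}e^{-A(2^j+\log n)/2}<1.
\]
The expectation conditioned on a partial assignment can be computed exactly in polynomial time: each unassigned point of $\supp\bx$ contributes a factor $1-1/(2M_j)$ to each term of $\bx$. Assigning the coordinates one at a time, without increasing this expectation, we find a partition with $\Phi<1$. Every member of $\mathcal L$ then has more than $2^j$ nonzero entries in every part. Hence
\[
S_i^{(j)}=S_i^{(j-1)}\cup T_{i\bmod M_j}
\]
satisfies \eqref{inv}.

Let $\bc$ be a codeword of weight at most $\beta d$. The average of $|\supp\bc\cap S_i^{(t)}|$ over $i$ is at most
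\[
\beta d\sum_{j=0}^t\frac1{M_j}\le2\beta A\bigl(2^{t+1}+(t+1)\log n\bigr)\le6\beta A\,2^t.
\]
For every $i$, apply Proposition \ref{small} to $\C$ punctured to $S_i^{(t)}$, with distance bound $2^t$ and the constant factor $6\beta A$. One of the lists contains the restriction of $\bc$. We lift all listed vectors to $\C$ and keep those of weight at most $\beta d$. In total, Proposition \ref{small} is used at most $(t+1)M_0$ times, so the running time is polynomial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $d=1,2,4,\dots$, use Proposition \ref{large} to list the codewords of weight at most $2d$. Stop when a nonzero codeword appears. Each call has $d\le d(\C)$, because $d=1$ or the previous call found no nonzero codeword. The last list determines $d(\C)$. One more call, with $d=d(\C)$ and factor $\beta$, completes the proof.
\end{proof}

\section{Applications}\label{s5}

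The \emph{girth} of a matroid is the least size of a circuit. The following corollary consists of Conjectures 5.1 and 5.2 of \cite{GGW}.

\begin{cor}
Let $\mathcal M$ be a minor-closed class of $\F_q$-represented matroids that does not contain all matroids over $\F_p$. The girth of a member of $\mathcal M$ can be computed from its matrix in deterministic polynomial time. In particular, this holds for every proper minor-closed class of binary matroids.
\end{cor}

\begin{proof}
Let $\N$ be generated by a matrix over $\F_p$ whose matroid is not in $\mathcal M$. If $\C$ is the row space of the input, then $\C^\perp$ is $\N^\perp$-free. The girth is infinite if $\C^\perp=0$, and it equals $d(\C^\perp)$ otherwise. Apply Theorem \ref{main}.
\end{proof}

Together with Vardy's theorem \cite{V}, this gives a dichotomy. Unless $\mathrm P=\mathrm{NP}$, the minimum distance is computable in polynomial time on a minor-closed class of binary codes if and only if the class is proper.

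Our second application concerns decoding.

\begin{cor}
Fix $q$, $\N$ and a positive integer $\beta$. Given a nonzero $\N$-free code $\C\subseteq\F_q^n$ and $\by\in\F_q^n$, one can list all codewords within Hamming distance $\beta d(\C)$ of $\by$ in deterministic polynomial time.
\end{cor}

\begin{proof}
If $\by\in\C$, translate the list from Theorem \ref{main}. Otherwise put $\C^+=\C+\F_q\by$.

We claim that $\C^+$ is $(\N\oplus\N)$-free. If not, the operations that turn $\C^+$ into $\N\oplus\N$ turn $\C$ into a subcode of codimension at most one. This subcode has the form $\{(\bx,\bz):f(\bx)+g(\bz)=0\}$ for linear forms $f,g$ on $\N$. If $f=0$, shortening at the second block gives $\N$. If $f\ne0$, puncturing at the first block gives $\N$. Both contradict the assumption on $\C$.

So Theorem \ref{main} applies to both $\C$ and $\C^+$. If $d(\C^+)=d(\C)$, list the members of $\C^+$ of weight at most $\beta d(\C)$, and subtract from $\by$ those that lie in $\by+\C$. Otherwise a minimum-weight member of $\C^+$ lies outside $\C$, and a scalar multiple of it equals $\by-\bc_0$ with $\bc_0\in\C$. Every required codeword is within distance $(\beta+1)d(\C)$ of $\bc_0$, and these can be listed by Theorem \ref{main}.
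\end{proof}

\section{Concluding remarks}\label{s6}

Our algorithm turns the search for a light codeword into the task of meeting the supports of the other codewords. We have shown that, once a minor over the prime field is excluded, light supports have large common parts. This leads to deterministic polynomial-time algorithms for the minimum distance and for list decoding, and it proves the conjecture of Geelen, Gerards and Whittle on computing girth over every finite field.

We have not tried to optimize the degree of the polynomial, which is very large and depends on $\N$. It would be interesting to know whether $d(\C)$ can be computed in time $f(q,\N)\,n^{O(1)}$ with an absolute exponent. It would also be interesting to find the true dependence on $\alpha$ and $d$ in Theorem \ref{piece}.

\end{document}
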